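\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dw}{\partial_\omega}

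\title[KAM with singular continuous spectrum]{KAM with singular continuous spectrum:\\ quasi-periodic breathers in quasicrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a KAM theorem for Hamiltonian lattices whose linear spectrum is porous, or has upper box dimension below $3/4$, with no assumption on its spectral type. It yields spatially localized quasi-periodic solutions, with any number of frequencies, for the nonlinear Schr\"odinger and Klein--Gordon equations on the Fibonacci chain at every coupling and on the critical almost Mathieu chain at almost every frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A lattice of anharmonic oscillators can confine energy to a few sites for all time. MacKay and Aubry \cite{MA} proved this for weakly coupled systems such as
\begin{equation}\label{eq:KG}
\ddot q_x+q_x+q_x^3+\eps (Hq)_x=0,\qquad x\in\Z^\nu,
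\end{equation}
and
\begin{equation}\label{eq:NLS}
i\dot\psi_x=\psi_x+|\psi_x|^2\psi_x+\eps(H\psi)_x,\qquad x\in\Z^\nu,
\end{equation}
where $H$ is a discrete Schr\"odinger operator. Their solutions, called \emph{breathers}, are periodic in time, so it suffices to keep the multiples of one frequency out of the linear spectrum.

Aubry raised the problem of constructing \emph{quasi-periodic} breathers by KAM methods (see the account in \cite[\S2]{Y2}). The harmonics $\omega\cdot k$, $k\in\Z^b$, are now dense in $\R$, and those which resonate with extended linear waves are expected to radiate the energy away \cite{FW}. Yuan \cite{Y1} solved the problem for lattices without continuous spectrum. Later constructions near an elliptic equilibrium, such as \cite{BW,GYZ,LW,SW1,SW2}, also work where the linear modes are localized.

This leaves out the two basic models of quasicrystalline and critical media, the Fibonacci Hamiltonian and the critical almost Mathieu operator. Their spectrum is purely singular continuous, so they have no normal modes and every linear wave packet spreads. We solve Aubry's problem for a class of lattices containing both. The only property of the spectrum that we use is its geometry as a subset of $\R$.

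\subsection{Informal statement of the results}

A set $\Sigma\subset\R$ is \emph{$p$-porous} if every interval $I'$ contains an interval of length $p|I'|$ disjoint from $\Sigma$. It is \emph{porous} if this holds for some $p>0$. The dimension of a porous set can be arbitrarily close to one.

\begin{thmx}[Quasi-periodic breathers]\label{thm:A}
Let $H$ be a bounded real symmetric operator of finite range on $\ell^2(\Z^\nu)$. Assume that $\spec H$ is porous or has upper box dimension less than $3/4$. Fix $b\ge2$ sites and a compact interval $I\subset(1,\infty)$. For each of the equations \eqref{eq:KG} and \eqref{eq:NLS} there are sets $\cG_\eps\subset I^b$ of Diophantine vectors, with
\[
\Leb(I^b\setminus\cG_\eps)\to0\qquad\text{as }\eps\to0,
\]
such that every $\omega\in\cG_\eps$ is the frequency of a smooth invariant $b$-torus in $\ell^2$. This torus is $\sqrt\eps$-close to the uncoupled one, on which only the $b$ chosen oscillators move, and it decays in space like $\exp(-|x|^\zeta)$ for some $\zeta>0$.

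If $b=2$, it is enough that $\spec H$ have upper box dimension less than one.
\end{thmx}

The precise version is Theorem \ref{thm:main}, which allows general oscillators and nonlinear couplings. There are no external parameters: the equation is fixed, and the frequencies are tuned by the amplitudes.

\subsection*{Quasicrystals}
Let $(H\psi)_x=\psi_{x+1}+\psi_{x-1}+V_x\psi_x$ on $\ell^2(\Z)$. The \emph{Fibonacci Hamiltonian} and the \emph{critical almost Mathieu operator} correspond respectively to
\[
V_x=\lambda\mathbf 1_{[1-\alpha_0,1)}(x\alpha_0+\vartheta \bmod 1),\quad \alpha_0=\tfrac{\sqrt5-1}{2},
\qquad\text{and}\qquad V_x=2\cos2\pi(x\alpha+\vartheta).
\]

\begin{thmx}[Breathers in a singular continuous medium]\label{thm:B}
The conclusion of Theorem \ref{thm:A} holds for every $b\ge2$ and every phase $\vartheta$ when $H$ is
\begin{enumerate}
\item[(i)] the Fibonacci Hamiltonian, for every $\lambda>0$;
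\item[(ii)] the critical almost Mathieu operator, for almost every $\alpha$;
\item[(iii)] the sum of $\nu$ Fibonacci Hamiltonians acting on the $\nu$ coordinates of $\Z^\nu$, for $\lambda\ge\lambda_0(\nu)$.
\end{enumerate}
In each case the spectrum of $H$ is purely singular continuous.
\end{thmx}

\begin{rem}
The parameter $\eps$ multiplies the hopping and the potential together, so it does not affect the spectral type. In \eqref{eq:NLS} it only fixes the amplitude. Indeed, $\Psi(t)=\eps^{-1/2}e^{it/\eps}\psi(t/\eps)$ solves $i\dot\Psi=H\Psi+|\Psi|^2\Psi$, and we obtain large localized quasi-periodic solutions of this equation.
\end{rem}

\subsection{Plan of the article}
\begin{itemize}
\item \textbf{Statement.} Sections \ref{sec:notation} and \ref{sec:main} contain the setting and the abstract theorem.
\item \textbf{Comparison.} Section \ref{sec:comparison} discusses earlier work and the new difficulty.
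\item \textbf{Construction.} We invert the linearized operator in Section \ref{sec:linear} and run a Newton scheme in Section \ref{sec:KAM}.
\item \textbf{Resonances.} Section \ref{sec:measure} shows that the conditions imposed in the scheme exclude few frequencies.
\item \textbf{Applications.} Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{sec:applications}.
\end{itemize}

\section{Notation, phase space and hypotheses}\label{sec:notation}

\subsection{Notation}
We put $\T=\R/2\pi\Z$ and use the sup norm on $\Z^b$ and $\Z^\nu$.
\begin{itemize}
\item $\Lambda_r(k)$ is the closed ball of radius $r$ about $k$ in $\Z^b$, and $\Lambda_r=\Lambda_r(0)$.
\item An \emph{$R$-chain} is a sequence $k_0,\dots,k_m$ in $\Z^b$ with $|k_{i+1}-k_i|\le R$. Its \emph{span} is $|k_m-k_0|$.
\item $\cN(\Sigma,r)$ is the least number of intervals of length $r$ that cover $\Sigma$.
\item $\dw=\omega\cdot\partial_\varphi$ is the derivative along the linear flow on $\T^b$, and $\langle f\rangle$ is the mean of $f$.
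\end{itemize}

\subsection{Phase space}
Let $X=\ell^2(\Z^\nu;\R^2)$, with norm $|\cdot|$, and let $J$ act at each site by $J(q,p)=(p,-q)$. We use the same symbols for complexifications. We study $\dot z=J\nabla\cH(z)$, where
\begin{equation}\label{eq:Ham}
\cH(z)=\sum_xh(z_x)+\frac\eps2\langle Az,z\rangle+\eps\sum_xW_x(z),
\end{equation}
under the following assumptions.
\begin{itemize}
\item \textbf{H1} \emph{(oscillators).} The function $h$ is real entire and $h(z)=\frac12|z|^2+O(|z|^3)$. There are a compact interval $I\subset(0,\infty)$ and a real-analytic family of embeddings $\xi(\cdot,w):\T\to\R^2$, $w\in I$, with $w\,\partial_\varphi\xi=J\nabla h(\xi)$.
\item \textbf{H2} \emph{(coupling).} The operator $A$ is bounded, symmetric and of finite range. Each $W_x$ is a real polynomial without terms of degree less than three, in the variables within a fixed distance of $x$. The degrees and coefficients are uniformly bounded.
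\end{itemize}
Fix distinct sites $x_1,\dots,x_b$, with $b\ge2$, and put $O=I^b$. For $\eps=0$ and $\omega\in O$, the map
\[
u_0(\varphi,\omega)=\sum_{j=1}^b\xi(\varphi_j,\omega_j)\,\delta_{x_j}
\]
parametrizes an invariant torus with frequency $\omega$.

\subsection{The phonon spectrum}
Set $B=1+\eps A$ and $\Gamma=iJ$. We take $\eps>0$ so small that $\frac34\le B\le\frac54$. The \emph{phonon spectrum} is
\[
\Sigma=\Sigma_\eps=\spec(\Gamma B).
\]
The operator $\Gamma$ is a self-adjoint involution, and $\Gamma B$ is conjugate by $B^{1/2}$ to the self-adjoint operator $B^{1/2}\Gamma B^{1/2}$. Hence $\Sigma\subset\{t\in\R:\frac34\le|t|\le\frac54\}$, and $\Sigma=-\Sigma$ by complex conjugation. The self-adjoint operator $D(t)=t\Gamma+B=\Gamma(t+\Gamma B)$ therefore satisfies
\begin{equation}\label{eq:D}
|D(t)z|\ge\tfrac12\dist(t,\Sigma)\,|z|,\qquad t\in\R.
\end{equation}
We assume one of the following, with constants independent of $\eps$.
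\begin{itemize}
\item \textbf{S1.} $\Sigma$ is $p$-porous.
\item \textbf{S2.} $\cN(\Sigma,r)\le Cr^{-d}$ for $0<r\le1$, where either $d<3/4$, or $b=2$ and $d<1$.
\end{itemize}
Under \textbf{S1}, if an interval is cut into $\lceil3/p\rceil$ equal parts, one part misses $\Sigma$. Iterating, we find $d<1$ such that for every interval $I'$
\begin{equation}\label{eq:assouad}
\cN(\Sigma\cap I',r|I'|)\le Cr^{-d},\qquad 0<r\le1.
\end{equation}
In both cases, then, $\cN(\Sigma,r)\le Cr^{-d}$ for some $d\in(0,1)$. We put
\[
\tau_0=\frac{b+1}{1-d},\qquad \zeta=\frac1{8\tau_0}.
\]
The letters $C,c$ denote positive constants depending on the data above, but not on $\eps$.

\subsection{Norms and dependence on the frequency}
Let $X_*\subset X$ be the space with norm $|z|_*=|(e^{|x|^\zeta}z_x)_x|$. For $f=\sum_kf_ke^{ik\cdot\varphi}$ with values in a Banach space, depending on $\omega\in\cG\subset O$, we define for $0\le s\le3$
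\[
\|f\|_s=\sum_{k\in\Z^b}e^{s\sqrt{|k|}}\,\|f_k\|,\qquad
\|f\|_{s,\cG}=\sup_{\omega\in\cG}\|f(\omega)\|_s+\sup_{\omega\ne\omega'\in\cG}\frac{\|f(\omega)-f(\omega')\|_s}{|\omega-\omega'|},
\]
and $[f]_{s,\cG}=\max_{|\alpha|_1\le2}\|\partial_\varphi^\alpha f\|_{s,\cG}$. In these norms, \emph{vectors are measured in $X_*$, and operators on $X$ are measured in the norm from $X$ to $X_*$}. An operator with $\|T\|_s<\infty$ is thus localized in space.

The norms are submultiplicative, because the square root is subadditive. Bounded operators of finite range are bounded on $X_*$, and multiplication by an element of $X_*$ maps $X$ to $X_*$. Expanding in power series, we see that
\[
u\mapsto\nabla\cH(u)\qquad\text{and}\qquad u\mapsto\nabla^2\cH(u)-B
\]
are analytic for $\|\cdot\|_{s,\cG}$ and bounded on bounded sets, uniformly in $s$, $\cG$ and $\eps$. Also $[u_0]_{3,O}\le C$.

\section{Main result for abstract lattices}\label{sec:main}

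A map $u:\T^b\to X$ parametrizes an invariant torus with frequency $\omega$ when
\[
\cF(u):=J\dw u+\nabla\cH(u)=0 .
\]

\begin{thm}[Localized KAM tori]\label{thm:main}
Assume \textbf{H1}, \textbf{H2}, and either \textbf{S1} or \textbf{S2}. For every $\varrho>0$ there is $\eps_0>0$ such that the following holds for $0<\eps<\eps_0$. There are a set $\cG\subset O$ of Diophantine vectors, with $\Leb(O\setminus\cG)\le\varrho$, and embeddings $u(\cdot,\omega):\T^b\to X_*$, $\omega\in\cG$, with
\[
\cF(u)=0,\qquad [u-u_0]_{2,\cG}\le\sqrt\eps .
\]
\end{thm}

In particular $u(\varphi+\omega t,\omega)$ solves the equations of \eqref{eq:Ham}. Its Fourier coefficients satisfy $|u_k(x)|\le C\exp(-2\sqrt{|k|}-|x|^\zeta)$, and the family is Lipschitz in $\omega$.

\begin{rem}
We make no claim about linear stability. For $b\ge3$, we do not know whether \textbf{S2} can be relaxed to $d<1$. A spectrum containing an interval, as in Problem 3 of \cite{Y2}, is outside the scope of the method.
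\end{rem}

\section{Earlier work and main difficulties}\label{sec:comparison}

KAM theory for infinite lattices goes back to Fr\"ohlich, Spencer and Wayne \cite{FSW}, whose unperturbed system consists of independent oscillators. In \cite{Y1} the coupling is at least cubic. This corresponds to $A=0$ and $\Sigma=\{\pm1\}$ in our notation. Linear hopping is allowed in \cite{BW,LW} for random potentials and in \cite{GYZ,SW1,SW2} for quasi-periodic ones, in each case in the regime of Anderson localization.

Two mechanisms were known to be compatible with continuous spectrum. A continuous symmetry can eliminate the small divisors \cite{JA,BV}; for \eqref{eq:NLS} this gives two frequencies. Alternatively, the background can be hyperbolic, so that it does not resonate with the torus \cite{FLS}. Neither applies to \eqref{eq:KG}, or to \eqref{eq:NLS} with $b\ge3$. Quasi-periodic breathers in the homogeneous Klein--Gordon chain are announced in \cite[\S1.5]{NCP}, with the proof in a companion paper that we have not seen. That chain has an interval of spectrum and lies outside our class. We know of no earlier result covering Theorem \ref{thm:B}(i) or (ii).

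The proof has to deal with three problems.
\begin{itemize}
\item \emph{A continuum of small divisors.} We must bound $|\omega\cdot k-t|$ from below uniformly in $t\in\Sigma$. A uniform family of such conditions, indexed by a set of box dimension less than one, reduces at each scale to finitely many conditions of small total measure. This counting appears in Dolgopyat, Fayad and Paradela \cite[\S8]{DFP}, for the frequencies of infinitely many particles. We use it in \eqref{eq:G0measure}.

\item \emph{Failure of the second Melnikov conditions.} For small $\lambda$ the Fibonacci spectrum is a thick Cantor set \cite{DG}, so $\Sigma-\Sigma$ contains an interval. Then \emph{every} non-resonant $\omega$ satisfies exact relations $\omega\cdot k=t-t'$ with $k\neq0$ and $t,t'\in\Sigma$. Resonant sites in $\Z^b$ therefore cannot be separated from one another. We prove instead that they do not form long chains (Proposition \ref{prop:chains}). This is the main new step. For porous sets it rests on a pair count in the manner of Kaufman's projection theorem \cite{Kau}, combined with an induction on scales.

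\item \emph{Absence of eigenfunctions.} We never diagonalize the linear part or restrict it to a finite region of $\Z^\nu$. The new spectrum created by the breather is controlled because the perturbation is localized, and hence almost of finite rank (Lemma \ref{lem:wegner}).
\end{itemize}

The remaining tools are adaptations of known ones. Multiscale inversion within a Newton scheme comes from \cite{FS,CW,Bo}. Chains of singular sites, and the variation of eigenvalues along rays in frequency space, are used as in Berti and Bolle \cite{BB1}. The triangular form of the linearized equation in a frame adapted to the torus follows \cite{BB2,FLS}. We prove the versions we need.

\section{The linearized operator}\label{sec:linear}

\subsection{Diophantine conditions and scales}
For $0<\gamma<1/2$ let
\[
\cG_0=\{\omega\in O:\ \dist(\omega\cdot k,\Sigma\cup\{0\})\ge\gamma|k|^{-\tau_0}\text{ for all }k\ne0\}.
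\]
For $Y\subset\R$ and $k\neq0$ we have
\begin{equation}\label{eq:slab}
\Leb\{\omega\in O:\omega\cdot k\in Y\}\le C\Leb(Y)/|k| .
\end{equation}
The $r$-neighbourhood of $\Sigma\cup\{0\}$ has measure at most $Cr^{1-d}$. Hence
\begin{equation}\label{eq:G0measure}
\Leb(O\setminus\cG_0)\le C\gamma^{1-d}\sum_{k\neq0}|k|^{-b-1}\le C\gamma^{1-d}.
\end{equation}

An integer $a\ge1$ and an exponent $\tau$, depending only on the data, are fixed in \eqref{eq:exponents}. Put $\chi=2a+2$. Given a large integer $N_0$, the \emph{scales} are the numbers $N_j=N_0^{\chi^j}$, $j\ge0$. Constants $C_*,c_*$ may depend also on $\gamma$ and $N_0$.

Let $T(\varphi)$ be a real symmetric operator on $X$, and consider
\begin{equation}\label{eq:L}
\cL=J\dw+B+T,\qquad (\cL v)_k=D(\omega\cdot k)v_k+\sum_{k'}T_{k-k'}v_{k'} .
\end{equation}
This operator is self-adjoint on $\ell^2(\Z^b;X)$, so $\cL+i\eta$ is invertible for $\eta>0$. We seek bounds that do not depend on $\eta$.

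\begin{defn}\label{def:admissible}
A site $k\in\Z^b$ is \emph{$N$-regular} if
\[
|(\cL+i\eta)v|_{\ell^2}\ge N^{-\tau}|v|_{\ell^2}\quad\text{for all $v$ supported in }\Lambda_{5N}(k).
\]
Otherwise it is \emph{$N$-singular}. A subset of $\Z^b$ is \emph{$N$-sparse} if
\begin{enumerate}
\item[(a)] it contains no site with $|k|\le N^{4\chi}$, and
\item[(b)] every $2N$-chain in it has span at most $N^a$.
\end{enumerate}
We call $\cL+i\eta$ \emph{admissible} if, at every scale $N$, its $N$-singular sites form an $N$-sparse set.
\end{defn}

\begin{prop}\label{prop:inverse}
Let $N_0$ be large, $1\le s\le3$, $\omega\in\cG_0$ and $\|T\|_s\le e^{-3\sqrt{N_0}}$. If $\cL+i\eta$ is admissible, then for $0<\sigma\le1$
\[
\|(\cL+i\eta)^{-1}f\|_{s-\sigma}\le\exp(C_*\sigma^{-4\chi})\|f\|_s .
\]
\end{prop}

\subsection{The multiscale estimate}
We keep the hypotheses of the proposition and write $v=(\cL+i\eta)^{-1}f\in\ell^2(\Z^b;X)$.

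\begin{lem}\label{lem:msa}
Let $\mu=2(\tau+b+1)$. If $N$ is a scale and $k_0$ is $N$-regular, then $|v_{k_0}|\le e^N\Phi+N^\mu V$, where
\[
\Phi=\sup_ke^{-s\sqrt{|k-k_0|}}|f_k|,\qquad V=\sup_ke^{-s\sqrt{\max(|k-k_0|,N)}}|v_k| .
\]
\end{lem}

\begin{proof}
For a nonempty set $\Lambda\subset\Lambda_{5N}(k_0)$, let $d_\Lambda(k)$ be the distance from $k$ to whichever of $\Lambda$ and $\Z^b\setminus\Lambda$ does not contain $k$. We have
\[
(\cL+i\eta)(\mathbf 1_\Lambda v)=\mathbf 1_\Lambda f+[T,\mathbf 1_\Lambda]v .
\]
The commutator involves only pairs $k,k'$ with exactly one member in $\Lambda$, and for these $|k-k'|\ge d_\Lambda(k')$. Since $k_0$ is regular,
\begin{equation}\label{eq:cut}
\max_\Lambda|v_k|\le N^\tau\,\#\Lambda\,\Big(\max_\Lambda|f_k|+2\|T\|_s\sup_{k'}e^{-s\sqrt{d_\Lambda(k')}}|v_{k'}|\Big).
\end{equation}
For $N=N_0$, the choice $\Lambda=\{k_0\}$ proves the lemma, because $\|T\|_se^{s\sqrt{N_0}}\le1$.

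Assume the lemma at a scale $\ell$, and let $N=\ell^\chi$. Put $\mathsf v(r)=\max_{\Lambda_r(k_0)}|v_k|$.

\smallskip
\emph{Step 1: a set with regular boundary.} Group the $\ell$-singular sites into clusters, two sites being in the same cluster if a $2\ell$-chain of $\ell$-singular sites joins them. Clusters have diameter at most $\ell^a$ and are more than $2\ell$ apart. For $0\le r\le4N$, let $\Lambda$ be the union of $\Lambda_r(k_0)$ and the $\ell$-neighbourhoods of all clusters within distance $\ell$ of it. Since $\ell^a+2\ell\le\sqrt N$,
\[
\Lambda_r(k_0)\subset\Lambda\subset\Lambda_{r+\sqrt N}(k_0).
\]
By construction, every $\ell$-singular site $k'$ has $d_\Lambda(k')>\ell$.

If $t=d_\Lambda(k')>\ell$, we use $|v_{k'}|\le\mathsf v(r+\sqrt N+t)$. If $d_\Lambda(k')\le\ell$, then $k'$ is $\ell$-regular and $|k'-k_0|\le r+2\sqrt N\le6N$, and we use the lemma at scale $\ell$. Inserting both bounds in \eqref{eq:cut} gives, for $0\le r\le4N$,
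\begin{equation}\label{eq:rec}
\mathsf v(r)\le CN^{\tau+b}\Big(e^{\ell+3\sqrt{6N}}\Phi+\ell^\mu\sup_{t\ge\ell}e^{-s\sqrt t}\,\mathsf v(r+2\sqrt N+t)\Big).
\end{equation}

\emph{Step 2: a maximum principle.} Let $\kappa=s/(2\sqrt N)$ and $\mathsf m=\sup_{r\ge0}e^{-\kappa r}\mathsf v(r)<\infty$. For $r\ge4N$ we have $\mathsf v(r)\le e^{s\sqrt r}V\le e^{\kappa r}V$. For $r\le4N$ we split the supremum in \eqref{eq:rec}.

If $\ell\le t\le N$, then $\kappa t\le s\sqrt t/2$, so
\[
e^{-s\sqrt t}\,\mathsf v(r+2\sqrt N+t)\le e^{\kappa r+3}e^{-\sqrt\ell/2}\,\mathsf m .
\]
If $t\ge N$, we use that the slope of $s\sqrt{\,\cdot\,}$ on $[N,\infty)$ is at most $\kappa$. This gives
\[
e^{-s\sqrt t}\,\mathsf v(r+2\sqrt N+t)\le e^{\kappa r+3}V .
\]
Since $N^{\tau+b}\ell^\mu\le N^{\mu-1}$, we obtain
\[
\mathsf m\le V+CN^{\tau+b}e^{\ell+3\sqrt{6N}}\Phi+CN^{\mu-1}\big(e^{-\sqrt\ell/2}\,\mathsf m+V\big).
\]
For $N_0$ large, the coefficient of $\mathsf m$ on the right is at most $1/2$. It follows that $|v_{k_0}|\le\mathsf m\le e^N\Phi+N^\mu V$.
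\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inverse}]
Assume $\|f\|_s=1$. It suffices to prove the bound with a loss $3\sigma$, for $\sigma\le1/3$.

\smallskip
\emph{Decay in $k$.} Choose $C_1$ so that $N^\mu e^{-\sigma\sqrt N}\le\frac12$ whenever $N\ge C_1\sigma^{-4}$. Given $k$, let $N$ be the least scale with $N\ge C_1\sigma^{-4}$ and $N^{4\chi}\ge|k|$. Then $k$ is $N$-regular by (a), and minimality gives
\[
N\le N_0+(C_1\sigma^{-4})^\chi+|k|^{1/4}.
\]
Put $s'=s-\sigma$. Since $|k|^{1/4}-\sigma|k|^{1/2}\le1/\sigma$, Lemma \ref{lem:msa} yields
\[
|v_k|\le\exp(C_*\sigma^{-4\chi})\,e^{-s'\sqrt{|k|}}+\tfrac12\sup_{k'}e^{-s'\sqrt{|k-k'|}}|v_{k'}| .
\]
Multiply by $\exp(s'\min(\sqrt{|k|},R))$, take the supremum over $k$, absorb the last term, and let $R\to\infty$. Summing the resulting bound over $k$, we get
\begin{equation}\label{eq:kdecay}
\sum_ke^{(s-2\sigma)\sqrt{|k|}}|v_k|\le\exp(C_*\sigma^{-4\chi}).
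\end{equation}

\emph{Decay in $x$.} Since $T$ maps $X$ to $X_*$, \eqref{eq:kdecay} gives a bound of the same form for $\|f-Tv\|_{s-2\sigma}$. Moreover,
\[
v_k=(D(\omega\cdot k)+i\eta)^{-1}(f-Tv)_k .
\]
We use a Combes--Thomas estimate. Let $\Delta=\gamma(1+|k|)^{-\tau_0}$, so that $\Delta\le\dist(\omega\cdot k,\Sigma)$. The function $\psi(x)=\min(|x|^\zeta,c\Delta|x|)$ is $c\Delta$-Lipschitz. As $B$ has finite range, $\|e^\psi Be^{-\psi}-B\|\le\Delta/4$ if $c$ is small, and the same holds for the truncations $\min(\psi,R)$. By \eqref{eq:D},
\[
\|e^\psi(D(\omega\cdot k)+i\eta)^{-1}e^{-\psi}\|_{X\to X}\le4/\Delta .
\]
Also $0\le|x|^\zeta-\psi\le C\Delta^{-2\zeta}\le C_*(1+|k|)^{1/4}$. The norm of $(D(\omega\cdot k)+i\eta)^{-1}$ on $X_*$ is thus at most $C_*\exp(C_*|k|^{1/4})$. A further loss $\sigma$ absorbs this factor, at the cost $\exp(C_*/\sigma)$.
\end{proof}

\begin{rem}\label{rem:lip}
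Suppose that the hypotheses hold for all $\omega\in\cG\subset\cG_0$, with the same $\eta$, and that $\|T\|_{s,\cG}\le1$. Then the estimate also holds for the norms $\|\cdot\|_{s,\cG}$, provided $s-\sigma\ge1$. Indeed,
\[
v(\omega)-v(\omega')=(\cL(\omega)+i\eta)^{-1}\Big(f(\omega)-f(\omega')-\big(J\partial_{\omega-\omega'}+T(\omega)-T(\omega')\big)v(\omega')\Big),
\]
and we divide the loss between the two resolvents and the derivative.
\end{rem}

\section{KAM for quasi-periodic breathers}\label{sec:KAM}

Here we prove Theorem \ref{thm:main}, postponing one measure estimate to Section \ref{sec:measure}.

\subsection{Inductive step}

\subsection*{A frame adapted to the torus}
Let $[u-u_0]_{s,\cG}\le c$, and write
\[
E=\cF(u),\qquad L=J\dw+\nabla^2\cH(u),\qquad U=\partial_\varphi u,\qquad Z=JU,\qquad Y=(U,Z).
\]
Let $\Pi_0$ be the projection of $X$ on the sites $x_1,\dots,x_b$. Let $\Pi=Y(Y^\top Y)^{-1}Y^\top$ be the orthogonal projection on the range of $Y$. For $u=u_0$, the matrix $Y^\top Y$ is diagonal and invertible, and $\Pi=\Pi_0$. Thus $\Pi$ is well defined and $\|\Pi-\Pi_0\|_{s,\cG}\le C[u-u_0]_{s,\cG}$. The operator
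\[
\widetilde Q=\big(1+(\Pi-\Pi_0)(2\Pi_0-1)\big)\big(1-(\Pi-\Pi_0)^2\big)^{-1/2}
\]
is orthogonal and satisfies $\widetilde Q\Pi_0=\Pi\widetilde Q$ \cite[I.4.6 and I.6.8]{Ka}. It commutes with $J$, since both projections do.

Put $Q=\widetilde Q(1-\Pi_0)$. Then $Q^\top Y=0$, and every $y\in X$ can be written
\begin{equation}\label{eq:recover}
y=Y(Y^\top Y)^{-1}Y^\top y+QQ^\top y .
\end{equation}
Define
\begin{equation}\label{eq:T}
T(u)=\Pi_0+Q^\top J(\dw Q)+Q^\top\nabla^2\cH(u)Q-B .
\end{equation}
Differentiating $Q^\top JQ=J(1-\Pi_0)$ shows that $T(u)$ is symmetric. The associated operator $\cL$ in \eqref{eq:L} commutes with $\Pi_0$, and $\cL w=Q^\top L(Qw)$ when $\Pi_0w=0$.

As $u_0$ vanishes off the chosen sites, we have, with $W=\sum_xW_x$,
\[
T(u_0)=\eps\big(\Pi_0A\Pi_0-\Pi_0A-A\Pi_0+(1-\Pi_0)\nabla^2W(u_0)(1-\Pi_0)\big).
\]
The operators $\widetilde Q-1$ and $\widetilde Q^\top-1$ are given by convergent series, each term of which contains a factor $\Pi-\Pi_0$. They are therefore localized and depend analytically on $u$. For $u,u'$ near $u_0$ we conclude that
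\begin{equation}\label{eq:Tbounds}
\|T(u_0)\|_{3,O}\le C\eps,\qquad \|T(u)-T(u')\|_{s,\cG}\le C[u-u']_{s,\cG}.
\end{equation}

\begin{prop}\label{prop:newton}
Let $2\le s\le3$, $0<\sigma\le1$, $\cG\subset\cG_0$ and $\eps+[u-u_0]_{s,\cG}\le c_*$. Assume that $\cL+i\eta$, with $T=T(u)$, is admissible for all $\omega\in\cG$. Put $\mathsf e=\|\cF(u)\|_{s,\cG}$ and $\Psi=\exp(C_*\sigma^{-4\chi})$, and suppose $\Psi\mathsf e\le1$. Then there is a real $v$ with
\[
[v]_{s-\sigma,\cG}\le\Psi\mathsf e,\qquad \|\cF(u+v)\|_{s-\sigma,\cG}\le\Psi\mathsf e\,(\mathsf e+\eta).
\]
\end{prop}

\begin{proof}
\emph{Triangular form.} Set
\[
E'=\partial_\varphi E,\quad M=U^\top U,\quad \Omega=U^\top JU,\quad S=Z^\top LZ,\quad K=Q^\top LZ,
\]
where $L$ acts on each column. We have $LU=E'$. For any functions $y,v$,
\begin{equation}\label{eq:green}
y^\top Lv-(Ly)^\top v=\dw(y^\top Jv).
\end{equation}
Integration by parts gives $\langle\Omega\rangle=0$. Since $U^\top E=\Omega\,\omega+\nabla_\varphi(\cH\circ u)$, also $\langle U^\top E\rangle=0$. By \eqref{eq:green},
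\begin{equation}\label{eq:Omega}
\Omega=\dw^{-1}(U^\top E'-E'^\top U).
\end{equation}

We look for $v=U\alpha+Z\beta+Qw$, where $\alpha,\beta$ take values in $\R^b$ and $\Pi_0w=0$. Note that
\[
L(U\alpha)=E'\alpha+Z\dw\alpha,\qquad L(Z\beta)=(LZ)\beta-U\dw\beta,\qquad U^\top Jv=\Omega\alpha-M\beta,\qquad Z^\top JQ=0 .
\]
Together with \eqref{eq:green}, these give the exact identities
\begin{align}
U^\top(Lv+E)&=-\dw(M\beta)+U^\top E+\{\dw(\Omega\alpha)+E'^\top v\},\label{eq:1}\\
Q^\top(Lv+E)&=\cL w+K\beta+Q^\top E+\{Q^\top E'\alpha\},\label{eq:2}\\
Z^\top(Lv+E)&=M\dw\alpha+S\beta+K^\top w+Z^\top E+\{Z^\top E'\alpha+\Omega\dw\beta\}.\label{eq:3}
\end{align}

\emph{The cohomological equations.} For real $f$ let $Rf=\operatorname{Re}(\cL+i\eta)^{-1}f$. Since $\cL$ is real,
\begin{equation}\label{eq:R}
\cL Rf=f+\eta\operatorname{Im}(\cL+i\eta)^{-1}f .
\end{equation}
We disregard the terms in braces and define
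\begin{gather*}
\beta=M^{-1}\big(\dw^{-1}(U^\top E)+\mathsf c\big),\qquad w=-R(K\beta+Q^\top E),\\
\alpha=-\dw^{-1}\big(M^{-1}(S\beta+K^\top w+Z^\top E)\big).
\end{gather*}
The vector $\mathsf c\in\R^b$ must be chosen so that the argument of the last $\dw^{-1}$ has mean zero. This is an affine equation for $\mathsf c$, with matrix
\[
\Theta=\big\langle M^{-1}SM^{-1}-M^{-1}K^\top R(KM^{-1})\big\rangle .
\]

\emph{The twist.} For $\eps=0$ and $u=u_0$, the quantities $E$, $\Omega$ and $K$ vanish. Let $\Theta_0=\langle M^{-1}SM^{-1}\rangle$ in this case. Differentiating $\cF(u_0)=0$ with respect to the parameter $\omega_j$ shows that $y=\partial u_0/\partial\omega_j$ satisfies $Ly=-Ze_j$, where $e_j$ is the $j$-th basis vector. Write $y=U\alpha+Z\beta$.

By \eqref{eq:1}, $\dw(M\beta)=0$. As $M\beta$ depends only on $\varphi_j$, it is a constant $\mathsf c_j$. Then \eqref{eq:3} gives $\Theta_0\mathsf c_j=-e_j$. Hence $\Theta_0$ is invertible on $O$, with an analytic inverse.

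In general, $K$ and the deviations of $M$ and $S$ from their unperturbed values are $O(\eps+[u-u_0]_{s,\cG})$. By \eqref{eq:Tbounds}, Proposition \ref{prop:inverse} and Remark \ref{rem:lip} apply if $c_*$ is small. They give $\|Rf\|_{1,\cG}\le C_*\|f\|_{2,\cG}$. After decreasing $c_*$, the matrix $\Theta$ is thus close to $\Theta_0$ in Lipschitz norm, and $\Theta^{-1}$ has Lipschitz norm at most $C$.

\emph{The new error.} The operators $\partial_\varphi$, $\dw$ and $\dw^{-1}$ cost a factor $C_*\sigma^{-C}$ for a loss $\sigma$, because $\cG\subset\cG_0$. The resolvent costs $\exp(C_*\sigma^{-4\chi})$. Only a bounded number of these operations occur. Dividing the loss among them, we obtain the bound on $v$.

By \eqref{eq:Omega}, every term in braces is a product of two factors, each bounded by $\exp(C_*\sigma^{-4\chi})\mathsf e$. The terms outside the braces cancel, apart from the error in \eqref{eq:2} coming from \eqref{eq:R}. That error is at most $\exp(C_*\sigma^{-4\chi})\eta\mathsf e$. By \eqref{eq:recover}, these estimates bound $Lv+E$. Finally,
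\[
\|\cF(u+v)-E-Lv\|_{s-\sigma,\cG}\le C\|v\|^2_{s-\sigma,\cG}.
\]
Enlarging $C_*$ completes the proof.
\end{proof}

\subsection{Initialization and convergence}

\subsection*{Non-resonance conditions}
Let $\cL_N(\omega,\theta)$ be the compression of $\cL(\omega)+\theta\Gamma$ to $\ell^2(\Lambda_{5N};X)$, and put
\[
g_N(\omega,\theta)=\dist(0,\spec\cL_N(\omega,\theta)).
\]
The compression of $\cL(\omega)$ to $\Lambda_{5N}(k)$ is a translate of $\cL_N(\omega,\omega\cdot k)$. We call $k$ \emph{$N$-resonant for $T$} if $g_N(\omega,\omega\cdot k)<2N^{-\tau}$.

Self-adjointness gives $|(\cL+i\eta)v|_{\ell^2}\ge|\cL v|_{\ell^2}$. Hence, for every $\eta$,
\begin{equation}\label{eq:stable}
\begin{gathered}
\text{if $\|T'-T\|_0\le N^{-\tau}$ and $k$ is not $N$-resonant for $T$,}\\
\text{then $k$ is $N$-regular for the operator defined by $T'$.}
\end{gathered}
\end{equation}

\begin{prop}\label{prop:measure}
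Let $\cG\subset\cG_0$, let $T$ be real symmetric with $\|T\|_{1,\cG}\le c$, and let $N\ge N(\gamma)$. There is a set of measure at most $C/N$ such that, for all $\omega\in\cG$ outside it, the $N$-resonant sites form an $N$-sparse set. The constants $c,C$ do not depend on $\gamma$.
\end{prop}

This is proved in Section \ref{sec:measure}.

\subsection*{The inductive constants}
Fix $\gamma$ small, then $N_0\ge N(\gamma)$ large, and then $\eps$ small. Set
\[
\eps_n=\eps^{\frac23(\frac54)^n},\qquad \eta_n=\eps_n^{1/2},\qquad \sigma_n=\frac1{2(n+1)^2},\qquad s_0=3,\qquad s_{n+1}=s_n-\sigma_n,
\]
and $\eta_{-1}=1$. Then $s_n>2$, and $\exp(C_*\sigma_n^{-4\chi})\le\eps_n^{-1/8}$ for all $n\ge0$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct sets $\cG_0\supset\cG_1\supset\cdots$ and maps $u_n$ on $\cG_n$ such that
\begin{equation}\label{eq:induction}
\|\cF(u_n)\|_{s_n,\cG_n}\le\eps_n,\qquad [u_{m+1}-u_m]_{s_{m+1},\cG_{m+1}}\le\eps_m^{7/8}\quad(m<n).
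\end{equation}
This holds for $n=0$, because $\|\cF(u_0)\|_{3,O}\le C\eps$.

Assume \eqref{eq:induction} for some $n$. Then $[u_n-u_0]_{s_n,\cG_n}\le\sqrt\eps$, and $T^{(n)}=T(u_n)$ has norm at most $C\sqrt\eps$. Obtain $\cG_{n+1}$ from $\cG_n$ by removing the exceptional sets of Proposition \ref{prop:measure} for $T^{(n)}$, at those scales $N$ with
\[
\eta_n<N^{-\tau}\le\eta_{n-1}.
\]
We claim that $J\dw+B+T^{(n)}+i\eta_n$ is admissible on $\cG_{n+1}$. At a scale with $N^{-\tau}\le\eta_n$, every site is regular. Any other scale was treated at some step $m\le n$, and \eqref{eq:Tbounds} gives
\[
\|T^{(n)}-T^{(m)}\|_0\le C\eps_m^{7/8}\le\eta_m<N^{-\tau}.
\]
By \eqref{eq:stable}, the $N$-singular sites are then $N$-resonant for $T^{(m)}$. They therefore form an $N$-sparse set, which proves the claim.

Proposition \ref{prop:newton} now provides $u_{n+1}=u_n+v$ with $[v]_{s_{n+1},\cG_{n+1}}\le\eps_n^{7/8}$. The new error is at most $2\eps_n^{11/8}\le\eps_{n+1}$, and the induction closes.

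On $\cG=\bigcap_n\cG_n$, the maps $u_n$ converge to a solution $u$ with $[u-u_0]_{2,\cG}\le\sqrt\eps$. It is an embedding, being $C^1$-close to $u_0$. Each scale was used exactly once, so
\[
\Leb(O\setminus\cG)\le C\gamma^{1-d}+C\sum_jN_j^{-1}\le C\gamma^{1-d}+C/N_0 .
\]
This is at most $\varrho$ if $\gamma$ is small and $N_0$ is large.
\end{proof}

\section{Measure estimates}\label{sec:measure}

A site can be resonant because a nearby harmonic is close to $\Sigma$, or because of spectrum created by $T$. We treat the two causes in turn.

\subsection{Chains of harmonics near the spectrum}

\begin{prop}\label{prop:chains}
Assume \textbf{S1} or \textbf{S2}. There are integers $a_0,\tau_1\ge1$ with the following property. For all large $N$, and all $\omega\in O$ outside a set of measure at most $1/N$, every $N$-chain satisfying
\begin{equation}\label{eq:near}
\dist(\omega\cdot k_i,\Sigma)\le\rho:=N^{-\tau_1}\quad\text{for all }i
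\end{equation}
has span at most $N^{a_0}$.
\end{prop}

The porous case depends on a statement about planar sets. If sufficiently many projections of such a set are porous, then its dimension is less than one.

\begin{lem}\label{lem:planar}
Assume \eqref{eq:assouad}, and put $d'=(1+d)/2$. There are an integer $n$ and a constant $C$ such that the following holds. Let $t_1,\dots,t_n\in[-1,1]$ be $\frac1{2n}$-separated, let $c_1,\dots,c_n\in\R$, let $0<\rho\le1$, and set
\[
\mathcal E=\{(\theta,w)\in\R^2:\ \dist(\theta+t_jw+c_j,\Sigma)\le\rho\text{ for all }j\}.
\]
Then the part of $\mathcal E$ in any dyadic unit square projects to a set of measure at most $C\rho^{1-d'}$ on the $w$-axis.
\end{lem}

\begin{proof}
Take $n=2^m$. Until $m$ is fixed, all constants are independent of $m$. We may assume $\mathcal E\ne\emptyset$.

For $0\le i\le m$, cut a dyadic square of side at least $2^i\rho$ into $4^i$ equal cells, and count the cells that meet $\mathcal E$. Let $M_i\le4^i$ be the maximum of this count over all such squares. Choose a square that attains $M_i$, let $r\ge\rho$ be the side of its cells, and pick one point of $\mathcal E$ in each cell that meets $\mathcal E$. Call this set of points $\mathcal Z$.

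Write $\pi_j(\theta,w)=\theta+t_jw+c_j$. We count in two ways the triples $(j,z,z')$ with
\[
z,z'\in\mathcal Z,\qquad |\pi_j(z)-\pi_j(z')|\le r .
\]

\emph{Lower bound.} The set $\pi_j(\mathcal Z)$ lies within $r$ of $\Sigma$, and in an interval of length $2^{i+1}r$. By \eqref{eq:assouad}, it is covered by $C2^{di}$ intervals of length $r$. The Cauchy--Schwarz inequality gives at least $cn2^{-di}M_i^2$ triples.

\emph{Upper bound.} For a pair $z,z'$, let $l\in\{0,\dots,i\}$ be least with $|z-z'|_\infty\le2^lr$. Given $z$ and $l$, there are at most $9M_l$ choices of $z'$. We claim that at most $Cn2^{-l}$ indices $j$ complete the pair to a triple. This is trivial for $l\le2$. If $l\ge3$ and one such $j$ exists, then $|w-w'|\ge2^{l-2}r$. All the relevant $t_j$ then lie in an interval of length $2^{3-l}$. The claim follows from their separation and from $2^l\le n$. So there are at most $CnM_i\sum_{l\le i}2^{-l}M_l$ triples.

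\emph{Induction on scales.} Put $S_i=\sum_{l\le i}2^{-l}M_l$. Comparing the two counts gives
\[
M_i\le C_22^{di}S_i,\qquad\text{and hence}\qquad S_i\big(1-C_22^{-(1-d)i}\big)\le S_{i-1}.
\]
Choose $i_0$ with $C_22^{-(1-d)i_0}\le\frac12$. We have $S_i\le2^{i_0+1}$ for $i\le i_0$, and the product $\prod_{i>i_0}(1-C_22^{-(1-d)i})$ is positive. Thus $S_m\le C$ and $M_m\le C2^{dm}$.

Now fix $m$ so large that $M_m\le2^{d'm}$. Starting from a unit square, subdivide repeatedly by the factor $2^m$, until the side lies in $[\rho,2^m\rho)$. At most $\rho^{-d'}$ of the final squares meet $\mathcal E$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chains} under \textbf{S1}]
Let $n$ be as in Lemma \ref{lem:planar} and let $R=2nN$. We exclude chains of span at least $R$, so that $a_0=2$ will do.

Stop such a chain the first time that $|k_i-k_0|\ge R$. Some coordinate of $k_i-k_0$, say the $\iota$-th, then has modulus at least $R$. This coordinate changes by at most $N$ at each step. Among the differences $k_i-k_0$ we can therefore select $p_1,\dots,p_n$ with
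\[
|p_j|\le2R,\qquad (2j-1)N<\pm p_{j,\iota}\le2jN,
\]
where the sign does not depend on $j$. The numbers $t_j=p_{j,\iota}/R$ lie in $[-1,1]$ and are $\frac1{2n}$-separated.

Fix $\iota$, the vectors $p_j$, and all coordinates of $\omega$ other than $\omega_\iota$. Put $c_j=\sum_{l\ne\iota}\omega_lp_{j,l}$. By \eqref{eq:near},
\[
(\omega\cdot k_0,R\omega_\iota)\in\mathcal E\cap\big([-3,3]\times RI\big).
\]
This rectangle meets at most $CR$ dyadic unit squares. By Lemma \ref{lem:planar}, $\omega_\iota$ belongs to a set of measure at most $C\rho^{1-d'}$ which does not depend on $k_0$.

There are at most $CN^{bn}$ choices of $\iota,p_1,\dots,p_n$. By Fubini's theorem, the excluded frequencies have measure at most $CN^{bn}\rho^{1-d'}$. This is less than $1/N$ if $\tau_1$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chains} under \textbf{S2}]
Choose $a_0$ with $a_0(1-d)>2b+3$, and let $R=N^{a_0}$. Stop a chain of span greater than $R$ at its first exit from $\Lambda_R(k_0)$. It then has at least $R/N$ distinct sites, all in $\Lambda_{2R}(k_0)$. We distinguish two cases, according to the dimension of the space generated by the vectors $k_i-k_0$.

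\smallskip
\emph{Dimension at least three.} Then $b\ge3$, so $d<3/4$. Choose three independent differences $p_1,p_2,p_3$. The point $(\omega\cdot p_j)_{j\le3}$ has the form $(y_j-y_0)_{j\le3}$, with $y_0,\dots,y_3$ within $\rho$ of $\Sigma$. Such points are covered by $C\rho^{-4d}$ cubes of side $\rho$.

The matrix with rows $p_j$ has a $3\times3$ minor which is a nonzero integer. The corresponding frequencies therefore have measure at most $C\rho^{3-4d}$. Summing over the $p_j$ gives $CR^{3b}\rho^{3-4d}$, which is at most $1/(2N)$ for $\tau_1$ large.

\smallskip
\emph{Dimension at most two.} The differences lie in a plane generated by two vectors of $\Lambda_N$. There are at most $CN^{2b}$ such planes. Each projects injectively to some coordinate plane, so it contains at most $(2t+1)^2$ points of $\Lambda_t$. The sum of $1/|k|$ over its lattice points with $0<|k|\le4R$ is thus at most $CR$.

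Let $r=N^{-2b-2}/R$. By \eqref{eq:slab}, after removing a set of measure $CN^{-2}$, we have $|\omega\cdot k|>r$ for all these points in all these planes. The chain then produces at least $R/N$ numbers $\omega\cdot k_i$ that are $r$-separated and within $\rho$ of $\Sigma$. For $\tau_1$ large we have $\rho\le r$, whence
\[
R/N\le Cr^{-d}=C(N^{2b+2}R)^d .
\]
For large $N$ this contradicts the choice of $a_0$.
\end{proof}

We can now fix the exponents used in Section \ref{sec:linear}:
\begin{equation}\label{eq:exponents}
a=a_0+\tau_1+b+\nu+3,\qquad \chi=2a+2,\qquad \tau=5\chi(\tau_0+b+\nu).
\end{equation}

\subsection{Spectrum created by the perturbation}
Let $T$ be as in Proposition \ref{prop:measure}. A Lipschitz map from a subset of $\R^b$ to a Banach space extends to $\R^b$, with Lipschitz constant multiplied by at most $C(b)$ and with values in the closed convex hull of its range. This is Whitney's construction; see \cite{JLS}. We may therefore assume that $T$ is defined on all of $O$, is real symmetric, and has $\|T\|_{1,O}$ small.

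We say that $(\omega,\theta)$ is \emph{$\rho$-far} if
\[
\dist(\theta+\omega\cdot k,\Sigma)\ge\rho\quad\text{for all }k\in\Lambda_{5N}.
\]
We foliate $O\times\R$ by segments of rays
\[
(\omega,\theta)=(y,\vartheta)/t,\qquad y_1=1 .
\]
The parameter $t=1/\omega_1$ stays in a compact subinterval of $(0,\infty)$. The vector $y$ and the Jacobian of these coordinates are bounded.

\begin{lem}\label{lem:wegner}
Let $N$ be large, $N^{-\tau}\le\rho\le1$ and $\delta'>0$. On each ray, the parameters $t$ for which $(\omega,\theta)$ is $\rho$-far and $g_N(\omega,\theta)\le\delta'$ have measure at most $CN^{b+\nu}\delta'/\rho$.
\end{lem}

\begin{proof}
We may assume $\delta'\le c\rho$. Let $F(t)=t\cL_N(y/t,\vartheta/t)$. This is the sum of an operator independent of $t$ and the compression of $t(B+T(y/t))$. Since $\frac34\le B\le\frac54$ and $T$ is small in Lipschitz norm,
\begin{equation}\label{eq:monotone}
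\tfrac12(t'-t)\le F(t')-F(t)\le2(t'-t),\qquad t<t'.
\end{equation}

\emph{A bound on the rank.} At a $\rho$-far point, the spectral subspace of $\cL_N$ for $(-\rho/4,\rho/4)$ has dimension at most $CN^{b+\nu}$. Indeed, let $v$ be in this subspace, and suppose that $(Tv)_k(x)=0$ for $|k|\le5N$ and $|x|\le N$. These are at most $CN^{b+\nu}$ linear conditions. By \eqref{eq:D} and the localization of $T$,
\[
\tfrac\rho2|v|_{\ell^2}\le\big(\tfrac\rho4+e^{-N^\zeta}\big)|v|_{\ell^2},
\]
which forces $v=0$ for large $N$.

\emph{Reduction to a finite matrix.} Let $r=\frac\rho4\min_O(1/\omega_1)$. Cut the range of $t$ into at most $C/\rho$ intervals of length at most $r/8$. Consider one that contains a $\rho$-far parameter $t_0$. Let $P$ be the spectral projection of $F(t_0)$ for $(-r,r)$, and let $P'=1-P$. The rank of $P$ is at most $CN^{b+\nu}$.

Throughout this interval, $\|P'FP\|\le r/4$. Moreover, $P'FP'$ has an inverse $G$ on the range of $P'$, with $\|G\|\le2/r$. On the range of $P$ define
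\[
\mathsf Z=P-GP'FP,\qquad \mathsf S=\mathsf Z^*F\mathsf Z .
\]
Then $|z|\le|\mathsf Zz|\le2|z|$, $P\mathsf Z=P$ and $P'F\mathsf Z=0$. The last two identities give
\[
\mathsf S(t')-\mathsf S(t)=\mathsf Z(t')^*\big(F(t')-F(t)\big)\mathsf Z(t).
\]
Thus $\mathsf S$ is a Lipschitz family of Hermitian matrices. By \eqref{eq:monotone} and the continuity of $\mathsf Z$, its derivative is at least $1/2$ almost everywhere. Its ordered eigenvalues therefore increase at rate at least $1/2$.

If $\mathsf S$ is invertible, so is $F$, and $F^{-1}=\mathsf Z\mathsf S^{-1}\mathsf Z^*+GP'$. Hence $g_N\le\delta'$ forces an eigenvalue of $\mathsf S$ into $[-C\delta',C\delta']$. On our interval this happens for a set of $t$ of measure at most $CN^{b+\nu}\delta'$. Summing over the intervals proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:measure}]
Put $\delta=N^{-\tau}$. We check the two conditions of Definition \ref{def:admissible}.

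\smallskip
\emph{Condition (a).} Let $\omega\in\cG_0$ and $|k|\le N^{4\chi}$. For $N\ge N(\gamma)$, the point $(\omega,\omega\cdot k)$ is $N^{-5\chi\tau_0}$-far. Apply Lemma \ref{lem:wegner} on the rays with $\vartheta=y\cdot k$, integrate in $y$, and sum over $k$. The frequencies for which one of these sites is resonant have measure at most
\[
CN^{4\chi b+b+\nu+5\chi\tau_0-\tau}\le C/N .
\]

\emph{Condition (b).} Let $\rho=(12N)^{-\tau_1}$. Remove the exceptional set of Proposition \ref{prop:chains}, applied with $12N$ in place of $N$. Define
\[
\mathcal Y(\omega)=\{\theta:\ (\omega,\theta)\text{ is $\tfrac\rho2$-far and }g_N(\omega,\theta)\le3\delta\}.
\]
This set lies in $[-CN,CN]$. By Lemma \ref{lem:wegner} and Fubini's theorem,
\[
\int_O\Leb\mathcal Y(\omega)\,d\omega\le CN^{b+\nu+1}\delta/\rho .
\]
After removing a further set of measure $C/N$, we have $\Leb\mathcal Y(\omega)\le n_*\delta$, where $n_*=N^{b+\nu+2}/\rho$.

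Call a site $k$ \emph{far} if $(\omega,\omega\cdot k)$ is $\rho$-far, and \emph{near} otherwise. Suppose that a $2N$-chain of resonant sites has span greater than $N^a$. After erasing loops and stopping it, we may assume that its sites are distinct and lie in a ball of radius $2N^a$.

The function $g_N$ is $1$-Lipschitz in $\theta$, and $\delta\le\rho/2$. Each far site $k$ of the chain thus gives an interval
\[
[\omega\cdot k-\delta,\omega\cdot k+\delta]\subset\mathcal Y(\omega).
\]
These intervals are disjoint, because $\omega\in\cG_0$ and $\gamma(4N^a)^{-\tau_0}>2\delta$. So the chain has at most $n_*$ far sites. They divide it into at most $n_*+1$ runs of near sites.

Every near site is within $5N$ of some $k'$ with $\dist(\omega\cdot k',\Sigma)<\rho$. A run of near sites therefore gives a $12N$-chain to which Proposition \ref{prop:chains} applies. The run has span at most $(12N)^{a_0}+10N$. The span of the whole chain is then at most
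\[
(n_*+1)\big((12N)^{a_0}+14N\big)\le CN^{a-1}<N^a,
\]
a contradiction.
\end{proof}

\section{Applications: proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:applications}

\subsection{Klein--Gordon and Schr\"odinger lattices}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For \eqref{eq:KG}, take $h=\frac12(p^2+q^2)+\frac14q^4$, $A(q,p)=(Hq,0)$ and $W_x=0$. The orbit of $h$ with amplitude $\mathsf a>0$ has period
\[
4\int_0^{\pi/2}\Big(1+\tfrac12\mathsf a^2(1+\sin^2\phi)\Big)^{-1/2}d\phi .
\]
This function has negative derivative and decreases from $2\pi$ to $0$. Hence \textbf{H1} holds for every compact $I\subset(1,\infty)$. Since $(\Gamma B)^2=1+\eps H$,
\[
\Sigma_\eps=\pm\sqrt{1+\eps\spec H}.
\]

For \eqref{eq:NLS}, write $\psi=q+ip$, and take $h=\frac12|\psi|^2+\frac14|\psi|^4$, $A(q,p)=(Hq,Hp)$ and $W_x=0$. Then \textbf{H1} holds with $\xi=\sqrt{w-1}\,e^{-i\varphi}$, and
\[
\Sigma_\eps=\pm(1+\eps\spec H).
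\]

In both cases, $\Sigma_\eps$ consists of two images of $\eps\spec H$ under maps that are bi-Lipschitz uniformly in $\eps$. Porosity is invariant under dilations. It is preserved, with a controlled constant, by bi-Lipschitz maps and by unions of two sets. Covering numbers grow by at most a constant factor. So \textbf{S1} or \textbf{S2} holds uniformly in $\eps$, and Theorem \ref{thm:main} applies.
\end{proof}

\subsection{The Fibonacci and almost Mathieu operators}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(i) For every $\lambda>0$, the Fibonacci spectrum $\Sigma^F_\lambda$ is independent of the phase and is a dynamically defined Cantor set \cite[Theorem 1.1]{DGY}. Such a set is porous, as we now check. By bounded distortion \cite[Chapter 4]{PT}, each interval of its Markov construction is comparable in length to its parent, and contains a gap of comparable length.

Let $I'$ be an interval. If its middle third misses $\Sigma^F_\lambda$, there is nothing to prove. Otherwise take a point of $\Sigma_\lambda^F$ in the middle third, and the largest interval of the construction that contains this point and lies in $I'$. If $|I'|$ is at most three times the diameter of $\Sigma^F_\lambda$, this interval contains a gap of length at least $c|I'|$. For longer $I'$ the porosity condition is trivial.

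The spectrum is purely singular continuous for all phases by \cite{Su,DL}.

\smallskip
(ii) Becker, Jitomirskaya and Krasovsky \cite{BJK} cover the spectrum by at most $q_n+q_{n-1}$ intervals of total length $O(1/q_n)$. Here the $q_n$ are the continued fraction denominators of the frequency. (Their chiral gauge halves the frequency, which is immaterial for a statement about almost every $\alpha$.) For almost every frequency, $q_n=q_{n-1}^{1+o(1)}$.

Given a small $r$, choose $n$ with $q_{n-1}<r^{-1/2}\le q_n$. Then
\[
\cN(\spec H,r)\le2q_n+\frac C{q_nr}\le r^{-1/2-o(1)} .
\]
The upper box dimension is thus at most $1/2$, which is less than $3/4$. The spectrum has measure zero, and there are no eigenvalues for any phase \cite{Ji}.

\smallskip
(iii) The spectrum is the $\nu$-fold sum $\Sigma^F_\lambda+\dots+\Sigma^F_\lambda$. Its upper box dimension is at most $\nu\dim_{\mathrm{box}}\Sigma^F_\lambda$, which tends to $0$ as $\lambda\to\infty$ \cite{DEGT}. The spectral measures of product vectors are convolutions of measures without atoms, and for large $\lambda$ they are carried by a null set. They are therefore singular continuous.
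\end{proof}

\end{document}
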